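\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[margin=1in]{geometry}

\title{On Frobenius splitting for conformal blocks of vertex algebras associated with affine Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}\newtheorem{rema}{Remark}[section]
\theoremstyle{plain}\newtheorem{propo}[rema]{Proposition}
\newtheorem{theo}[rema]{Theorem}
\newtheorem{defi}[rema]{Definition}
\newtheorem{lemma}[rema]{Lemma}
\newtheorem{corol}[rema]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
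\newcommand{\gh}{\widehat{\mathfrak{g}}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study the conformal blocks obtained by reducing modulo $p$ the integral forms of affine vertex operator algebras and their modules. Summed over all levels and highest weights, they form a commutative algebra. For $\mathfrak{sl}_r$ and $p>r^2(r-1)$, we prove that this algebra is strongly $F$-regular for every smooth pointed projective curve. Under the same hypothesis, all moduli spaces of semistable parabolic bundles of rank $r$ with fixed determinant are globally $F$-regular. In rank two, where the hypothesis is $p\geq 5$, this proves the Frobenius splitting conjecture of Mehta and Ramadas.
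\end{abstract}

\section{Introduction}

A main reason for constructing integral forms of vertex algebras (\cite{B}, \cite{DG}, \cite{Mc}) is that they can be reduced modulo a prime $p$. For an affine Lie algebra $\gh$, McRae \cite{Mc} showed that Garland's lattices \cite{G} give integral forms of the vertex operator algebras $L_{\gh}(\ell,0)$ and their modules at all integral levels. Thus the conformal blocks of these algebras can be defined on curves in characteristic $p$. There they have a structure with no counterpart over $\mathbb{C}$: the $p$th power of a conformal block of level $\ell$ is a conformal block of level $p\ell$, and this operation is additive. For highest weight modules of a reductive group, the analogous map has a retraction compatible with products. This is the Frobenius splitting of the flag variety, one of the basic tools of modular representation theory. In this paper we construct such a retraction for conformal blocks on an arbitrary curve.

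In geometric terms, the question is whether moduli spaces of parabolic bundles with fixed determinant are Frobenius split. Mehta and Ramadas \cite{MR} proved this in rank two, for $p\geq 5$ and a \textit{generic} curve, and they conjectured it for every curve. Sun and Zhou \cite{SZ1} extended the conjecture to all ranks and to the stronger property of global $F$-regularity. They proved that the moduli spaces in characteristic zero are of globally $F$-regular type, which concerns unspecified primes depending on the curve, and in \cite{SZ2} they obtained Frobenius splitting in higher rank for generic curves. Degeneration to a nodal curve, the method of \cite{MR}, says nothing about a given curve. Special curves are a real concern here, since for the Jacobian, Frobenius splitting fails whenever the curve is not ordinary.

We prove global $F$-regularity in rank $r$ whenever $p>r^2(r-1)$, with no condition on the genus, the curve, the marked points or the weights (Theorem \ref{moduli}). We also prove that the algebra of conformal blocks for $\mathfrak{sl}_r$ is strongly $F$-regular (Theorem \ref{main}). This settles the conjecture of Mehta and Ramadas in the characteristics they considered, and the conjecture of Sun and Zhou outside an explicit finite set of primes for each rank. We do not treat the remaining primes or other Lie algebras.

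Our approach uses no degeneration. It is known from work of Hara \cite{Har} and of Mehta and Srinivas \cite{MSr} that the de Rham complex converts vanishing theorems for differential forms into splittings of Frobenius. We apply this idea to bundles trivialized at many points, and we tensor with the Steinberg module in order to descend the splitting, as in \cite{Ma2} and \cite{Has}. The main point is that the required cohomology can then be computed on the stack of all bundles, where polyvector fields are given by inserting the adjoint representation at moving points of the curve.

In Section 2, we define conformal blocks for the integral forms and identify them with sections of line bundles. In Section 3, we prove an auxiliary vanishing theorem for these line bundles. In Section 4, we bound the cohomology that appears when insertions collide, and we deduce vanishing theorems for polyvector fields. We construct the equivariant splitting in Section 5, and in Section 6 we prove the main theorems.

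\section{Integral forms and conformal blocks}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$, $r\geq 2$, $G=SL_r$, and $\mathfrak{g}=\mathfrak{sl}_r$. We represent weights by vectors $\nu\in\Z^r$, so that $(1,\ldots,1)$ represents zero, and we set
\begin{equation}
 \rho=(r-1,\ldots,1,0),\qquad \theta=(1,0,\ldots,0,-1).
\end{equation}
We write $\leq$ for the dominance order on vectors with the same sum. The \textit{level} of a dominant weight $\lambda$ is $\lambda_1-\lambda_r$, and $\nabla(\lambda)$ is the dual Weyl module of highest weight $\lambda$.

For $\lambda$ of level at most $\ell$, let $L_{\gh}(\ell,\lambda)_\Z$ be the lattice in the standard $\gh$-module $L_{\gh}(\ell,\lambda)$ generated from a highest weight vector by the operators $x_\alpha(m)^j/j!$. By Section 3 of \cite{Mc}, $L_{\gh}(\ell,0)_\Z$ is the vertex ring generated by the vectors $\frac{x_\alpha(-1)^j}{j!}\mathbf{1}$, and the $L_{\gh}(\ell,\lambda)_\Z$ are modules for it. We write $L_{\gh}(\ell,\lambda)_k$ for the tensor product with $k$.

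Let $C$ be a smooth connected projective curve of genus $g$ over $k$, with distinct points $x_1,\ldots,x_n$, $n\geq 1$, and local coordinates $t_a$ at these points. Suppose $f\in R=\cO(C\setminus\{x_1,\ldots,x_n\})$ has expansions $\sum_m f_{a,m}t_a^m$. We define operators $x_\alpha(f)^{(j)}$ on $\bigotimes_a L_{\gh}(\ell,\lambda^a)_k$ by
\begin{equation}\label{rootops}
 \sum_{j\geq 0}u^j x_\alpha(f)^{(j)}=\bigotimes_{a=1}^n\prod_{m\in\Z}\ \sum_{j\geq 0}(uf_{a,m})^j\frac{x_\alpha(m)^j}{j!}.
\end{equation}
A \textit{conformal block} is a linear functional on the tensor product which vanishes on the images of all $x_\alpha(f)^{(j)}$ with $j\geq 1$. Let $\mathbb{V}$ be the direct sum of the spaces of conformal blocks over all $\ell\geq 0$ and all $\vec\lambda=(\lambda^1,\ldots,\lambda^n)$. The homomorphisms
\begin{equation}\label{cartan}
 L_{\gh}(\ell+\ell',\lambda+\lambda')_\Z\rightarrow L_{\gh}(\ell,\lambda)_\Z\otimes L_{\gh}(\ell',\lambda')_\Z
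\end{equation}
that match highest weight vectors make $\mathbb{V}$ a commutative $k$-algebra, the \textit{algebra of conformal blocks}.

\begin{defi}
A domain $A$ of characteristic $p$ is strongly $F$-regular if for every non-zero $a\in A$ there are a power $q=p^e$, $e\geq 1$, and an $A^q$-linear map $A\rightarrow A^q$ sending $a$ to $1$. A normal variety $M$ is globally $F$-regular if for every effective divisor $\Delta$, the map $\cO_M\rightarrow F^e_*\cO_M(\Delta)$ splits for some $e\geq 1$, where $F$ is the Frobenius morphism.
\end{defi}
We do not require $A$ to be Noetherian. For projective $M$ it is enough to consider Cartier divisors (\cite{Sm}, Theorem 3.10).

For a line bundle $\delta$ on $C$, let $\cB_\delta$ be the stack of rank $r$ bundles $E$ on $C$ with an isomorphism $\det E\cong\delta$. It is smooth and irreducible, and it has quasi-compact open substacks whose complements have arbitrarily large codimension. In a bounded range of degrees, the cohomology of a perfect complex of bounded amplitude can be computed on such an open substack. We set $\cL=\det R\Gamma(C,E)^{-1}$. A $G$-module $V$ and a point $x\in C$ determine an \textit{evaluation bundle} $V_x$ on $\cB_\delta$, once we trivialize the line $\delta_x$.

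Let $\cP_\delta$ be the stack of such bundles together with a complete flag $E=E_{a,0}\supset\cdots\supset E_{a,r}=E(-x_a)$ at each $x_a$. It has the line bundles
\begin{equation}
 \cL(\ell,\vec\nu)=\cL^\ell\otimes\bigotimes_{a,j}(E_{a,j-1}/E_{a,j})^{\nu^a_j}.
\end{equation}
For dominant weights, Kempf's vanishing theorem gives
\begin{equation}\label{kempf}
 H^j(\cP_\delta,\cL(\ell,\vec\lambda))=H^j\Big(\cB_\delta,\cL^\ell\otimes\bigotimes_a\nabla(\lambda^a)_{x_a}\Big).
\end{equation}
The following result is proved over $\mathbb{C}$ in \cite{BL} and \cite{LS}. We write $\lambda^*$ for the highest weight dual to $\lambda$.

\begin{propo}\label{blocks}
 The space of conformal blocks of level $\ell$ and weights $\vec\lambda^*$ is $H^0(\cP_\cO,\cL(\ell,\vec\lambda))$. Thus $\mathbb{V}\cong\bigoplus_{\ell,\vec\nu}H^0(\cP_\cO,\cL(\ell,\vec\nu))$ as algebras, where the sum is over all integers $\ell$ and all tuples of weights.
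\end{propo}
\begin{proof}
 The product of $n$ affine flag varieties is a torsor over $\cP_\cO$ under the ind-group $SL_r(R)$. By the Borel-Weil theorem in arbitrary characteristic (\cite{Ma1}, \cite{F}), the sections of $\cL(\ell,\vec\lambda)$ on this product are the functionals on $\bigotimes_aL_{\gh}(\ell,\lambda^{a*})_k$ if the weights are dominant of level at most $\ell$, and are zero otherwise. Multiplication of sections is dual to (\ref{cartan}). Since $\mathbb{G}_a$ has no non-trivial characters, the root subgroups of $SL_r(R)$ act through (\ref{rootops}). So we need to show that a functional fixed by elementary matrices is fixed by $SL_r(R)$.

Its stabilizer is closed. It contains every matrix congruent to $1$ modulo a nilpotent ideal, because such a matrix is a product of elementary matrices. Hence if a connected scheme of finite type maps to $SL_r(R)$ and one of its closed points maps to the stabilizer, the whole scheme does. It remains to connect each $k$-point to a product of elementary matrices. Since $R$ is a Dedekind domain, $SL_r(R)$ is generated by elementary matrices and $SL_2(R)$, so we may assume $r=2$. Let the first column be $(a,b)$; we may assume $b\neq 0$. The column $(1-u+ua,ub)$ is unimodular over an open subset of the $u$-line containing $0$ and $1$. Completing it to a matrix of determinant $1$ gives the required family, up to elementary factors at $u=0$ and $u=1$.
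\end{proof}

We will also use the fiber $X_\delta$ over $\delta$ of the determinant map from the stack of rank $r$ bundles to the Picard scheme. The stacks $\cB_\delta$ and $X_\delta$ are gerbes over the same stack, with bands $\mu_r$ and $\mathbb{G}_m$. So they have the same vector bundles with trivial action of scalars, and these have the same cohomology. The other isotypic components of a vector bundle have no cohomology.

\begin{lemma}\label{levelzero}
 We have $R\Gamma(\cB_\delta,\cO)=k$. If $S$ is a smooth variety and $\cF$ is a vector bundle on $\cB_\delta\times S$, then all higher direct images of $\cF$ on $S$, including the zeroth, are coherent.
\end{lemma}
\begin{proof}
 We work on $X_\delta$. Fix $j$ and a quasi-compact open $U$ whose complement has codimension at least $j+2$. Let $A$ be the sum of $r$ copies of a line bundle of very large degree, and let $Q$ be the projective scheme of subsheaves $E\subset A$ of rank $r$ and determinant $\delta$. The spaces $\Hom(E,A)$ form a vector bundle over $U$. By evaluating at $j+2$ points we see that the non-injective maps have codimension at least $j+2$ in it, while the injective maps form an open subscheme of $Q$. Pullback to a vector bundle is injective on cohomology, so
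\begin{equation}
 H^j(U\times S,\cF)=H^j(X_\delta\times S,\cF)\rightarrow H^j(Q\times S,\cF)
\end{equation}
is injective for $S$ affine. This proves coherence.

For the first assertion, it is enough by \cite{CR} to show that $Q$ is a smooth rational variety. Put $T=A/E$. The differential of the determinant map on the smooth Quot scheme is, up to sign, the surjection $\Hom(E,T)\rightarrow\Ext^1(T,T)$ followed by the trace to $H^1(C,\cO)$. The trace is surjective by Serre duality, because no non-zero $1$-form annihilates a quotient of $A$ of length greater than $r(2g-2)$. So $Q$ is smooth. It maps to the linear system $|\det A\otimes\delta^{-1}|$ with fibers of constant dimension, and the generic fiber is a Weil restriction of $\mathbb{P}^{r-1}$. Since $Q$ is equidimensional, it is irreducible and rational.
\end{proof}

\section{Cohomology of line bundles}

In this section $p$ is arbitrary. We need the following statement, which in characteristic zero is due to Teleman \cite{T1}.

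\begin{propo}\label{vanishing}
 If $\ell\geq 0$ and all $\lambda^a$ are dominant of level at most $\ell$, the groups (\ref{kempf}) vanish for $j>0$.
\end{propo}

We will show that a cohomology class is determined by the restriction of an extension of it to a finite Quot scheme. These Quot schemes, and the passage to varying determinant, come from the work of Belkale \cite{Be} and of Marian and Oprea \cite{MO} on strange duality. We need a derived form of the classical description of the socle of a complete intersection by a determinant. For Grothendieck duality and its compatibility with derived base change, see \cite{Lu}, Section 6.4.

\begin{lemma}\label{socle}
 Let $U$ be a smooth stack and $f:\mathcal{R}\rightarrow U$ a separated representable morphism of derived stacks of finite presentation. Let $K=[K^0\xrightarrow{d}K^1]$ be a complex of vector bundles of the same rank $m$ on $\mathcal{R}$. Suppose $K$ has a section whose derived zero locus is a section $\sigma$ of $f$. Then $\det d$ factors as
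\begin{equation}
 \cO_\mathcal{R}\rightarrow\sigma_*\cO_U\xrightarrow{\ b\ }(\det K)^{-1},
\end{equation}
where the adjoint $\cO_U\rightarrow\sigma^!(\det K)^{-1}$ of $b$ is an isomorphism.
\end{lemma}
\begin{proof}
 In the space $\mathrm{Mat}_m\times\mathbb{A}^m$ of pairs $(d,v)$, consider the complete intersections $\Xi=\{dv=0\}$ and $\Xi_0=\{v=0\}$, both of codimension $m$. By Cramer's rule, $\det d$ induces a map $b_0:\cO_{\Xi_0}\rightarrow\cO_\Xi$. Comparing the Koszul complexes of $dv$ and $v$ shows that $b_0$ is the dual, shifted by $m$, of the restriction $\cO_\Xi\rightarrow\cO_{\Xi_0}$. That is, $b_0$ is the counit of duality for $\Xi_0\subset\Xi$. The complex $K$ and its section define a morphism $\mathcal{R}\rightarrow[\Xi/GL_m\times GL_m]$ under which $\Xi_0$ pulls back to $\sigma(U)$. Let $b$ be the pullback of $b_0$.

The last assertion is local near $\sigma(U)$, so we may trivialize $K^0$ and $K^1$. The map $v:\mathcal{R}\rightarrow\mathbb{A}^m_U$ is unramified along $\sigma(U)$. Hence, \'etale locally, $\mathcal{R}$ is closed in a scheme $S$ \'etale over $\mathbb{A}^m_U$, and $d$ extends to $S$. The map from $\mathcal{R}$ to the derived zero locus of $dv$ in $S$ becomes an isomorphism after derived base change to $\{v=0\}$, so it is \'etale along $\sigma(U)$. On this zero locus the pullback of $b_0$ is again the counit, since duals of perfect complexes commute with base change to $S$.
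\end{proof}

\begin{proof}[Proof of Proposition \ref{vanishing}]
 The case $\ell=0$ is Lemma \ref{levelzero}, so assume $\ell>0$. We regard parabolic bundles as vector bundles on the root stack of $C$ along the $x_a$, of some order at least $r+\ell$ and prime to $p$. Degrees and determinants refer to the underlying bundles on $C$. We write $\Theta(E,E')=\det\RHom(E,E')^{-1}$.

For each $a$ choose an $r$-element subset $I_a\subset\{0,\ldots,r+\ell-1\}$. Let $X$ be the stack of parabolic bundles of rank $r$ and degree $\deg\delta$ having weights $I_a$ at $x_a$, and let $X_0$ be its fiber over the point $\delta$ of the Picard scheme. Let $F_0$ be a bundle of rank $\ell$ with the complementary weights. In the sheaf of all homomorphisms $E\rightarrow F_0$, the parabolic ones satisfy one condition for each pair $i\in I_a$, $i'\notin I_a$ with $i'<i$. The numbers of such $i'$, as $i$ runs through $I_a$, form an arbitrary partition in an $r\times\ell$ box. So for suitable $I_a$, the line bundle $\cA_0=\Theta(E,F_0)$ on $X_0$ pulls back to $\cL(\ell,\vec\lambda)$ on $\cP_\delta$. We can choose the degree of $F_0$ so that $\chi(E,F_0)=0$, unless $\mu_r$ acts non-trivially on $\cL(\ell,\vec\lambda)$, in which case there is no cohomology. Thus we must show that $H^j(X_0,\cA_0)=0$.

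Fix $E_0\in X_0$. Let $Z$ be the stack of parabolic bundles $W$ with the same rank, weights and determinant as $E_0\oplus F_0$. It is a flag bundle over a stack of bundles of rank $r+\ell$ with fixed determinant, so $R\Gamma(Z,\cO)=k$ by Lemma \ref{levelzero}. Let $P$ be the stack of inclusions of sheaves $E\subset W$ with $E\in X$ and $W\in Z$. The projection $\pi:P\rightarrow Z$ is representable and proper \cite{OS}. The stack of short exact sequences is smooth since $\Ext^2=0$, and the determinant of the middle term is a smooth map on it. Hence $P$ is smooth and agrees with the corresponding derived moduli stack. The relative tangent complex of $\pi$ is $\RHom(E,W/E)$, so $\dim P=\dim Z$ and $\omega_\pi=\Theta(E,W/E)$.

For families $E,E'$ in $X$, put $e=\det E\otimes\delta^{-1}$ and $e'=\det E'\otimes\delta^{-1}$. The determinant of cohomology of a product of two virtual bundles of rank zero is the Deligne pairing of their determinants (\cite{D2}, Section 7). The contributions of the flags cancel in such a product. Applying this to $W$ and to $E$, we obtain
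\begin{equation}\label{deligne}
 \Theta(E',W/E)\cong\Theta(E',F_0)\otimes\Theta(E_0,W/E)\otimes\langle e',e\rangle^{-1}
\end{equation}
on $X\times P$. Set $\cA=\Theta(E,F_0)\otimes\langle e,e\rangle^{-1}$ on $X$ and $\cA'=\Theta(E_0,W/E)$ on $P$. Then $\cA$ extends $\cA_0$, we have $\omega_\pi\cong\cA\otimes\cA'$, and the restriction of (\ref{deligne}) to $X_0\times P$ is $\cA_0\boxtimes\cA'$. Let $\vartheta$ be the canonical section of this last bundle, that is, the determinant of the rank zero complex $\RHom(E',W/E)$.

We claim that every $s\in H^j(X_0,\cA_0)$ extends to a class $\tilde s\in H^j(X,\cA)$. Let $(J,\Theta_J)$ be the Jacobian. The tensor product map $X_0\times J\rightarrow X$ is a base change of $[r]:J\rightarrow J$. The pullback of $\cA$ is $\cA_0\boxtimes\cM$, where $\cM$ is numerically $(r\ell+2r^2)\Theta_J$. The twists of $[r]_*\cM\otimes\cO(-\Theta_J)$ by $\mathrm{Pic}^0(J)$ have no higher cohomology, so $[r]_*\cM$ is globally generated (\cite{PP}, Theorem 2.4). Hence some $t\in H^0(J,\cM)$ restricts on the scheme $J[r]$ to a generator of the socle at the origin, extended by zero. The dualizing sheaf of $[r]$ is trivial, and the corresponding trace of $s\boxtimes t$ restricts on $X_0$ to a non-zero multiple of $s$. This proves the claim.

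Now let $j>0$, and take a quasi-compact open $U\subset X_0$ with the same $H^j$. Applying the trace map of $\pi$ gives
\begin{equation}
 \tau=\Tr_\pi(\tilde s\cdot\vartheta)\in H^j(U\times Z,\cA_0\boxtimes\cO)=H^j(U,\cA_0).
\end{equation}
We may compute $\tau$ by restricting to the graph of any map $U\rightarrow Z$. First take a constant map to a general point. The fiber of $\pi$ there is finite or empty, so $\tilde s$ vanishes on it and $\tau=0$.

Next take the map $E'\mapsto E'\oplus F_0$, and let $\mathcal{R}$ be the derived fiber product $U\times_ZP$. The composite $E'\rightarrow W\rightarrow W/E$ is a section of $K=\RHom(E',W/E)$ on $\mathcal{R}$, and $K$ has a global two-term presentation because $\mathcal{R}$ is quasi-compact. A null-homotopy of this section is a map $E'\rightarrow E$ over $W$.Such a map is an isomorphism, since $E'$ and $E$ have the same numerical invariants. So the derived zero locus is the section $\sigma:E'\mapsto(E'\subset E'\oplus F_0)$, and Lemma \ref{socle} applies. It shows that on $\mathcal{R}$ the class $\tilde s\cdot\vartheta$ is the image of $\sigma^*\tilde s=s$ under a map $\sigma_*\cA_0\rightarrow f^!\cA_0$ whose adjoint is an automorphism of $\cA_0$. Taking the trace, we find that $\tau$ is a unit times $s$. Hence $s=0$.
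\end{proof}

\section{Evaluation bundles and polyvector fields}

From now on we assume
\begin{equation}\label{hyp}
 p>r^2(r-1).
\end{equation}
This implies
\begin{equation}\label{hyp2}
 p>r^2,\qquad p\geq 3(r-1),\qquad p-r+1\geq 2r(r-1).
\end{equation}
Let $\St=\nabla((p-1)\rho)$ be the Steinberg module. We will need two levels, $0$ and $\ell_1=2r(p-1)$.

\begin{defi}
 The cost $c_\ell(V)$ of a finite-dimensional $G$-module $V$ is the least $c\geq 0$ with the following property. Let $x\in C$, $b\in\Z$, and let $\cG$ be a tensor product of evaluation bundles at points other than $x$. If $H^j(\cB_\delta,\cL^\ell\otimes\nabla(\lambda)_x\otimes\cG)=0$ for all $j>b$, all $\delta$ and all $\lambda$ of level at most $\ell$, then $H^j(\cB_\delta,\cL^\ell\otimes V_x\otimes\cG)=0$ for all $j>b+c$ and all $\delta$.
\end{defi}
Starting from Proposition \ref{vanishing} and treating one point at a time, we get
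\begin{equation}\label{additive}
 H^j\Big(\cB_\delta,\cL^\ell\otimes\bigotimes_a(V_a)_{x_a}\Big)=0\quad\mathrm{for}\quad j>\sum_ac_\ell(V_a)
\end{equation}
for any distinct points $x_a$. If $V$ is an iterated extension in the derived category of objects $V'[-t]$, with $t\geq 0$, then $c_\ell(V)\leq\max(t+c_\ell(V'))$.

For $y\in\Z^r$, let $y^+$ be its decreasing rearrangement, and set
\begin{equation}
 d(y)=\#\{(a,b,t)\mid t\geq 1,\ y_a-y_b>tp\}.
\end{equation}
We use two consequences of the strong linkage principle (\cite{J}, II.6.13; see also II.6.6 and II.6.20). First, if the simple module $S(\mu)$ is a composition factor of the cohomology on the flag variety of the line bundle of weight $y-\rho$, then $\mu+\rho\leq y^+$ and $d(\mu+\rho)\leq d(y)$. Second, $d(\nu+\rho)<d(\mu+\rho)$ for every composition factor $S(\nu)$ of $\nabla(\mu)/S(\mu)$. By induction,
\begin{equation}\label{resolve}
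 \begin{gathered}
 S(\mu)\ \mbox{is an iterated extension of objects}\ \nabla(\nu)[-t]\\
 \mbox{with}\ \nu\leq\mu\ \mbox{and}\ 0\leq t\leq d(\mu+\rho)-d(\nu+\rho).
 \end{gathered}
\end{equation}
For strictly decreasing $y$, we abbreviate $c_\ell(\nabla(y-\rho))$ to $c_\ell(y)$. Setting $\kappa=\ell+r$, we have $c_\ell(y)=0$ if $y_1-y_r<\kappa$.

\begin{lemma}\label{hecke}
 Let $y$ be strictly decreasing, and let $y'$ be either $(y_2,\ldots,y_r,y_1-\kappa)$ or $(y_r+\kappa,y_1,\ldots,y_{r-1})$. Then
\begin{equation}
 c_\ell(y)\leq\max_z\big(r-1+d(y')-d(z)+c_\ell(z)\big),
\end{equation}
where $z$ runs over strictly decreasing vectors with $z\leq(y')^+$ and $d(z)\leq d(y')$, and an empty maximum is $0$.
\end{lemma}
\begin{proof}
 Pass to flags $E=E_0\supset\cdots\supset E_r$ at $x$, and regard $E_1$ as the underlying bundle, with the flag $E_1\supset\cdots\supset E_r\supset E_1(-x)$. Since $\cL(E)=\cL(E_1)\otimes(E_0/E_1)^{-1}$, this changes the weight $y-\rho$ into $y'-\rho$, for the first choice of $y'$. The inverse operation gives the second choice. Thus, at the price of changing $\delta$, we may replace $\nabla(y-\rho)$ by the cohomology complex of the weight $y'-\rho$ on the flag variety. This complex lies in degrees at most $r-1$, by Kempf vanishing on the fibers of a projection to $\mathbb{P}^{r-1}$. Now apply (\ref{resolve}) to its composition factors.
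\end{proof}

\begin{lemma}\label{costs}
 Let $\nu\in\Z^r$ be dominant, $y=\nu+\rho$, and $|\nu|=\sum_a|\nu_a|$. Then
\begin{align}
 c_0(y)&\leq\max(|\nu|-1,0)\quad\mbox{if}\ y_1-y_r\leq p,\label{small}\\
 c_0(y)&\leq d(y)+\Big(1-\frac{1}{r}\Big)|\nu|+r-2,\label{large}\\
 c_{\ell_1}(y)&\leq d(y)+\frac{(r-1)(2r+1)}{r(2p-1)}\sum_a(\nu_a-\nu_r).\label{high}
\end{align}
The bounds (\ref{large}) and (\ref{high}) also hold for the cost of $S(\nu)$.
\end{lemma}
\begin{proof}
 For (\ref{small}), as long as $y_1-y_r\geq r$, replace $y$ by $(y')^+$, where $y'=(y_2,\ldots,y_r,y_1-r)$. This process terminates, and it does not increase $y_1-y_r$. So Bott's theorem applies at each step (\cite{J}, II.5.5): either $y'$ has a repeated entry and all cohomology vanishes, or the cohomology is shifted by the number of inversions of $y'$. If two of the $y_a$ are congruent modulo $r$, the first case eventually occurs and the cost is $0$.

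Otherwise, extend $\nu$ periodically and define the bijection $w(a)=a-\nu_a$ of $\Z$. The total shift is the number of pairs $a<b$ with $w(a)>w(b)$, counted modulo translation by $r$. We bound it as in \cite{DiG}. For fixed $a$, at most $\max(-\nu_a-1,0)$ such pairs have $w(a)>b$. For fixed $b$, at most $\max(\nu_b,0)$ have $w(a)\leq b$. So the total is at most $|\nu|-1$ if some $\nu_a<0$, and by symmetry the same holds if some $\nu_a>0$.

We prove (\ref{large}) by induction on $|\nu|$. If all $|\nu_a|\leq r-1$, then $y_1-y_r\leq 3(r-1)\leq p$ and $|\nu|\leq r(r-1)$, so it follows from (\ref{small}). Otherwise $\nu_1\geq r$ or $\nu_r\leq-r$, and we use the first or the second case of Lemma \ref{hecke}, respectively. Here $d(y')\leq d(y)$ because $r\leq p$. Sorting a vector does not increase its distance to $\rho$, so $|(y')^+-\rho|\leq|\nu|-r$. For any $\eta\in\Z^r$,
\begin{equation}
 |\eta|\geq\max_{0\leq b\leq r}\Big(\sum_{a\leq b}\eta_a-\sum_{a>b}\eta_a\Big),
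\end{equation}
with equality if $\eta$ is dominant. Hence $|z-\rho|\leq|\nu|-r$ for each $z$ in Lemma \ref{hecke}, which completes the induction.

For (\ref{high}) we have $\kappa=r(2p-1)$. If $y_1-y_r\geq\kappa$, use the first case of Lemma \ref{hecke}. Since $\kappa<2rp$, we have $d(y')\leq d(y)+2r(r-1)$. Each $z$ satisfies $z_r\geq y_r$, so passing from $y$ to $z$ lowers $\sum_a(\nu_a-\nu_r)$ by at least $\kappa$. Induction on this sum gives (\ref{high}).

The last assertion follows from (\ref{resolve}), since $|\nu|$ and $\sum_a(\nu_a-\nu_r)$ are monotone functions of the dominant weight $\nu$.
\end{proof}

\begin{propo}\label{collision}
 Let $i\geq 1$, and let $V$ be a finite-dimensional $G$-module whose weights are sums of $i$ weights of $\mathfrak{g}$. Then
\begin{equation}
 c_0(V)\leq 2i-1,\qquad c_{\ell_1}(V)\leq 2i-2,\qquad c_{\ell_1}(\End(\St)\otimes V)\leq 2i-2.
\end{equation}
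Moreover, $c_{\ell_1}(\End(\St))=0$.
\end{propo}
\begin{proof}
 We may assume $V=S(\mu)$ with $\mu\leq i\theta$, so that $|\mu|\leq 2i$. For $y=\mu+\rho$, the inequality $y_a-y_b>tp$ implies $\mu_a-\mu_b>t(p-r+1)$. So by (\ref{hyp2}),
\begin{equation}\label{depth}
 d(\mu+\rho)\leq\frac{\sum_{a<b}(\mu_a-\mu_b)}{p-r+1}\leq\frac{2i(r-1)}{p-r+1}\leq\frac{i}{r}.
\end{equation}
If $2i\leq p-r+1$, then $S(\mu)=\nabla(\mu)$ and (\ref{small}) gives $c_0(V)\leq 2i-1$. Otherwise $i/r>r-1$, and (\ref{large}) gives $c_0(V)\leq 2i-i/r+r-2<2i-1$.

Now consider level $\ell_1$, and suppose first that $i<p$. For dominant $\nu\leq i\theta$, the module $\End(\St)\otimes\nabla(\nu)$ is filtered by dual Weyl modules \cite{Ma2}. Their levels are at most $2(p-1)(r-1)+2i\leq\ell_1$. So this module and $\nabla(\nu)$ have cost $0$; taking $\nu=0$ gives the last assertion. By (\ref{resolve}) and (\ref{depth}), the two costs in question are at most $\lfloor i/r\rfloor\leq 2i-2$.

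Finally, suppose $u=i/p\geq 1$. Let $S(\nu)$, with $\sum_a\nu_a=0$, be a composition factor of $V$ or of $\End(\St)\otimes V$. Then $\nu\leq(p-1)(r-1,r-3,\ldots,1-r)+i\theta$, so
\begin{equation}
 d(\nu+\rho)<\frac{(2p-1)(r^3-r)/6+2i(r-1)}{p}\leq u\Big(\frac{r^3-r}{3}+2(r-1)\Big)
\end{equation}
and
\begin{equation}
 \frac{\sum_a(\nu_a-\nu_r)}{r(2p-1)}\leq\frac{(p-1)(r-1)+i}{2p-1}\leq\frac{ur}{2}.
\end{equation}
By (\ref{high}), $c_{\ell_1}(S(\nu))<u(r-1)(8r^2+5r+12)/6$. The coefficient of $u$ equals $9$ for $r=2$, and it is at most $2r^2(r-1)$ for $r\geq 3$. In both cases it is at most $2p-1$ by (\ref{hyp}). So the cost is less than $(2p-1)u\leq 2i-1$.
\end{proof}

Now fix $\delta$, and write $\cB=\cB_\delta$. Let $D$ be a reduced divisor of degree $m$ on $C$. We consider the perfect complex and the vector bundle
\begin{equation}
 \cT=R\Gamma(C,\mathfrak{sl}(E)(-D))[1],\qquad\cG=\cL^{\ell_1}\otimes\bigotimes_{x\in D}\End(\St)_x
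\end{equation}
on $\cB$. The adjoint representation has Dynkin index $2r$, so $\det\cT\cong\cL^{2r}$. Exterior and divided powers of complexes are derived.

\begin{theo}\label{polyvector}
 For $i\geq 1$ we have
\begin{align}
 H^j(\cB,\Lambda^i\cT)&=0\quad\mbox{for}\ j>i,\label{first}\\
 H^j(\cB,\cG\otimes\Lambda^i\cT)&=0\quad\mbox{for}\ j\geq i.\label{second}
\end{align}
\end{theo}
\begin{proof}
 By d\'ecalage, $\Lambda^i\cT=\Gamma^i(R\Gamma(C,\mathfrak{sl}(E)(-D)))[i]$. Let $\cF_i$ be the sheaf of $S_i$-invariants in the direct image of $\mathfrak{sl}(E)(-D)^{\boxtimes i}$ on $\cB\times\Sym^iC$. It is locally free, since the maps $\prod_a\Sym^{i_a}C\rightarrow\Sym^iC$ are finite and flat. The symmetric K\"unneth formula for coherent sheaves (\cite{D1}, Section 5.5) says that the derived direct image of $\cF_i$ on $\cB$ is $\Lambda^i\cT[-i]$. Thus we must show that $\cF_i$ has no cohomology above degree $2i$, and that $\cG\otimes\cF_i$ has none above degree $2i-1$.

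Let $z=\sum_{a=1}^si_az_a$ be a closed point of $\Sym^iC$, where the $z_a$ are distinct and $i_a\geq 1$. The restriction of $\cF_i$ to $\cB\times\{z\}$ is a tensor product of bundles associated with representations of the jet groups of $G$ at the $z_a$. The $a$th factor is filtered by evaluation bundles of $G$-modules whose weights are sums of $i_a$ weights of $\mathfrak{g}$. By Proposition \ref{collision} and (\ref{additive}), the cohomology of $\cF_i$ on $\cB\times\{z\}$ lies in degrees at most $2i-s$, and that of $\cG\otimes\cF_i$ lies in degrees at most $2i-2s$. This includes the case that some $z_a$ lie in $D$.

The higher direct images on $\Sym^iC$ are coherent by Lemma \ref{levelzero}. Applying Nakayama's lemma along a regular system of parameters, we see that the $c$th direct image vanishes near $z$ if $H^c$ of the fiber at $z$ vanishes. The divisors supported at no more than $s$ points form a closed set of dimension $s$. So if the $c$th direct image is non-zero, its support has dimension at most $s$ for some $s\geq 1$ with $c\leq 2i-s$ in the first case, or with $c\leq 2i-2s$ in the second. The Leray spectral sequence gives the required bounds.
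\end{proof}

\section{Frobenius splitting for framed bundles}

Let $H=\prod_{x\in D}G$, and let $Y\rightarrow\cB$ be the $H$-torsor of trivializations along $D$. The tangent complex of $Y$ is the pullback of $\cT$, and $\dim Y=N=(r^2-1)(m+g-1)$. Let $\cU\subset\cB$ be the quasi-compact open substack where the largest and smallest Harder-Narasimhan slopes differ by less than $m$. We have $\Hom(E,E(-D))=0$ on $\cU$, so its preimage $Y^\circ\subset Y$ is a smooth algebraic space.

We first show that removing the complement of $\cU$ does not affect (\ref{second}). The method is that of \cite{T2} and \cite{HL}; it involves only weights of $\mathbb{G}_m$.

\begin{propo}\label{truncate}
 If $m$ is sufficiently large, then $H^i(\cU,\cG\otimes\Lambda^i\cT)=0$ for $1\leq i\leq N$.
\end{propo}
\begin{proof}
 We can exhaust $\cB$ by adding Harder-Narasimhan strata to $\cU$ one at a time. So by (\ref{second}), it is enough to show that the local cohomology along each stratum $\Sigma$ outside $\cU$ is zero in all degrees. The stratum is smooth. If $\cN$ is its normal bundle, the local cohomology has an exhaustive increasing filtration whose quotients are shifts of
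\begin{equation}\label{local}
 R\Gamma\big(\Sigma,\det\cN\otimes(\Sym^c\cN^*)^*\otimes\cG\otimes\Lambda^i\cT\big),\qquad c\geq 0.
\end{equation}

One of the two extreme slopes differs from $\mu(E)$ by at least $m/2$. Break the Harder-Narasimhan filtration next to that slope, obtaining $0\rightarrow E'\rightarrow E\rightarrow E''\rightarrow 0$ with ranks $r'$ and $r''$. Then
\begin{equation}\label{gap}
 \Delta:=r'r''(\mu(E')-\mu(E''))\geq\frac{m}{2}\,r\min(r',r'')\geq\frac{m}{2}(r'r''+1).
\end{equation}
Let $t\in\mathbb{G}_m$ act on $E'$ by $t^{-r''}$ and on $E''$ by $t^{r'}$. We divide all weights by $r$, so that $\mathcal{H}om(E',E'')$ has weight $1$. This $\mathbb{G}_m$ is central in the automorphism groups of the stack $\Sigma'$ of pairs $(E',E'')$ that occur, so complexes of positive weights on $\Sigma'$ have no cohomology.

The map $\Sigma\rightarrow\Sigma'$ is the vector bundle stack of $\RHom(E'',E')[1]$, which has weight $-1$. Hence the derived direct image of $\cO_\Sigma$ has non-negative weights. The coefficient in (\ref{local}) has a finite filtration by pullbacks from $\Sigma'$, and it is enough to show that these have positive weights.

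The bundle $\cN$ is filtered by the groups $\Ext^1$ from Harder-Narasimhan factors of larger slope to those of smaller slope. So its weights are $0$ and $1$, and $\det\cN$ has weight $-\chi(E',E'')=\Delta+r'r''(g-1)$. By the Riemann-Roch theorem, $\cL^{\ell_1}=(\det\cT)^{p-1}$ has weight $2(p-1)\Delta$. The weights of each $\End(\St)_x$ are at least $-(p-1)r'r''$, and those of $\Lambda^i\cT$ are at least $-i\geq-N$. By (\ref{gap}), every weight is at least
\begin{equation}
 (2p-1)\Delta-(p-1)mr'r''-r^2-N\geq(p-r^2+1)m-r^2-(r^2-1)(g-1).
\end{equation}
This is positive for large $m$, independently of $\Sigma$, because $p>r^2$.
\end{proof}

Let $\St_H$ be the Steinberg module of $H$, and let $\cO^p\subset\cO$ denote the subsheaf of $p$th powers.

\begin{theo}\label{steinberg}
 If $m$ is sufficiently large, the inclusion $\St_H\otimes\cO^p_{Y^\circ}\subset\St_H\otimes\cO_{Y^\circ}$ has an $H$-equivariant $\cO^p_{Y^\circ}$-linear retraction.
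\end{theo}
\begin{proof}
 Let $F:Y\rightarrow Y^{(1)}$ be the relative Frobenius morphism, with $H$ acting on $Y^{(1)}$ through $H^{(1)}$. We work in the derived category of $[Y^{(1)}/H]$. We first replace $\cB$ by a quasi-compact open substack containing $\cU$, so large that $H^{i+1}(\cB,\Lambda^i\cT)$ is unchanged for $i\leq N$.

We use the conjugate filtration on the de Rham complex of the stack $Y$. Explicitly, take the \v{C}ech nerve of a smooth affine atlas of $\cB$, and pull it back to a simplicial smooth $H$-scheme $Y_\bullet\rightarrow Y$. Let $\Phi_i$ be the totalization of the direct images on $Y^{(1)}$ of the complexes $\tau_{\leq i}F_*\Omega^\bullet_{Y_\bullet}$. The Cartier isomorphism and flat descent for exterior powers of the cotangent complex (\cite{BMS}, Theorem 3.1) give $\Phi_0=\cO_{Y^{(1)}}$ and triangles
\begin{equation}
 \Phi_{i-1}\rightarrow\Phi_i\rightarrow(\Lambda^i\cT^{(1)})^*[-i].
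\end{equation}
Over $Y^\circ$, the natural map from $F_*\Omega^\bullet_{Y^\circ}$ to $\Phi_N$ is an isomorphism.

The obstruction to extending a map $\St_H\otimes\Phi_{i-1}\rightarrow\St_H\otimes\cO$ to $\St_H\otimes\Phi_i$ lies in
\begin{equation}\label{obstruction}
 H^{i+1}\big([Y^{(1)}/H],\End(\St_H)\otimes\Lambda^i\cT^{(1)}\big).
\end{equation}
The fibers of $[Y^{(1)}/H]\rightarrow\cB^{(1)}$ are classifying stacks of the Frobenius kernel $H_1$. The module $\St_H$ is simple and projective over $H_1$ (\cite{J}, II.3.18 and II.10.2), so $R\Gamma(H_1,\End(\St_H))=k$. Hence (\ref{obstruction}) is the Frobenius twist of $H^{i+1}(\cB,\Lambda^i\cT)$, which vanishes by (\ref{first}). Starting with the identity for $i=0$ and then restricting to $Y^\circ$, we obtain a morphism
\begin{equation}
 \psi:\St_H\otimes F_*\Omega^\bullet_{Y^\circ}\rightarrow\St_H\otimes\cO_{Y^{\circ(1)}}
\end{equation}
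in the equivariant derived category, which restricts to the identity on $\St_H\otimes\cO_{Y^{\circ(1)}}$.

Now filter the de Rham complex by the degree of forms. Duality for $F$ identifies the dual of $F_*\Omega^i_{Y^\circ}$ with $F_*(\Lambda^i\cT\otimes(\det\cT)^{p-1})$. So for $1\leq i\leq N$,
\begin{equation}
 \Hom\big(\St_H\otimes F_*\Omega^i_{Y^\circ}[-i],\St_H\otimes\cO_{Y^{\circ(1)}}\big)=H^i(\cU,\cG\otimes\Lambda^i\cT)=0
\end{equation}
by Proposition \ref{truncate}. Therefore $\psi$ vanishes on $\St_H\otimes F_*\Omega^{\geq 1}_{Y^\circ}$, and it factors through $\St_H\otimes F_*\cO_{Y^\circ}$. The resulting map of sheaves is the required retraction.
\end{proof}

\section{$F$-regularity for conformal blocks and moduli spaces}

Choose $D$ with $m\geq 6$ so large that Theorem \ref{steinberg} holds, and let $B$ be a Borel subgroup of $H$ with maximal torus $T$. Then $\cP=[Y/B]$ is the stack of bundles with determinant $\delta$ and complete flags along $D$.

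We recall some features of the construction of moduli spaces of parabolic bundles by geometric invariant theory, which is valid in any characteristic (\cite{MSe}; see also \cite{SZ1}, Section 3). For a given choice of weights, the semistable locus has a normal projective moduli space $M$, and $\cO_M$ is the direct image of its structure sheaf. The preimage of an affine open subset of $M$ is the quotient stack of an affine variety by a reductive group. A power of the line bundle defining the weights descends to an ample line bundle on $M$. The stable locus is a $\mu_r$-gerbe over a smooth open subset $M^s$.

We reserve the notation $M$ and $M^s$ for the parabolic weights $0,\frac{1}{r},\ldots,\frac{r-1}{r}$ at all points of $D$, which correspond to the anticanonical bundle of $\cP$. For a parabolic subbundle $E'$ with quotient $E''$, the parabolic Euler characteristics satisfy
\begin{equation}
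 -\chi(E',E'')-\chi(E'',E')=r'r''(2g-2+m),
\end{equation}
and $E'$ violates stability exactly when $-\chi(E',E'')\geq-\chi(E'',E')$. The bundles having a subbundle of this numerical type form a locus of codimension at least $-\chi(E',E'')\geq 2$. Thus the complement of the stable locus has codimension at least $2$ in $\cP$. Further, a subbundle of a semistable parabolic bundle satisfies $2r'r''(\mu(E')-\mu(E''))\leq mr'r''$. By (\ref{gap}), the semistable locus therefore lies over $\cU$.

\begin{propo}\label{stable}
 The variety $M^s$ is globally $F$-regular.
\end{propo}
\begin{proof}
 Let $\St_e$ be the $e$th Steinberg module of $H$, which is the tensor product of the Frobenius twists $\St_H^{(j)}$ for $0\leq j<e$. Composing Frobenius twists of the map in Theorem \ref{steinberg}, we get $H$-equivariant retractions $\St_e\otimes\cO_{Y^\circ}\rightarrow\St_e\otimes\cO^q_{Y^\circ}$ for $q=p^e$.

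Let $I_e$ be the $B$-module $\St_e$, twisted by a character so that its $B$-stable line $kv$ is fixed. The invariants in $I_e$ of the $e$th Frobenius kernel of $B$ are just $kv$, and this kernel acts trivially on $q$th powers. So for each $B$-stable open $V\subset Y^\circ$, taking invariants and $q$th roots gives a map
\begin{equation}\label{descend}
 \varphi_e:(I_e\otimes\cO(V))^B\rightarrow\cO(V)^B,\qquad\varphi_e(v\otimes 1)=1.
\end{equation}
It is $p^{-e}$-linear, meaning that it is additive and $\varphi_e(a^qw)=a\varphi_e(w)$ for $a\in\cO(V)^B$.

In particular, $a\mapsto\varphi_1(v\otimes a)$ is a Frobenius splitting of $M^s$. By duality it is given by a section $\sigma$ of $\omega_{M^s}^{1-p}$ whose Frobenius trace is $1$. This section extends to the semistable locus, and a power of it descends to a section of an ample line bundle on $M$. So its non-vanishing locus is an affine open subset $\mathrm{Spec}\,A$ of $M$.

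Let $V\subset Y^\circ$ be the preimage of $\mathrm{Spec}\,A$. As $Y\rightarrow\cP$ is affine and $Y^\circ$ is an algebraic space, $V$ is the quotient of an affine variety by a free action of a reductive group. Hence $V$ is a smooth affine variety, and $A=\cO(V)^B$.

We show that $A$ is strongly $F$-regular, by an argument similar to that of \cite{Has}. Let $a\in A$ be non-zero. Since $\cO(V)$ is regular, it has a $p^{-e}$-linear endomorphism sending $a$ to $1$, for some $e$. Composing with the projection onto $T$-invariants gives a $p^{-e}$-linear map
\begin{equation}
 A\rightarrow\cO(V)^T=(k[B/T]\otimes\cO(V))^B.
\end{equation}
Its image is a finitely generated $A$-module, since $A$ is finite over $A^{p^e}$. The $B$-module $k[B/T]$ is the injective hull of $k$, and it is the increasing union of the $I_f$, with $v$ corresponding to $1$ (\cite{J}, Chapter II.10). So for large $f$ we can compose with the map $\varphi_f$ of (\ref{descend}). We obtain a $p^{-e-f}$-linear map $A\rightarrow A$ sending $a$ to $1$.

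Now let $s$ be a non-zero section of a line bundle $\cM$ on $M^s$. On $M^s\cap\mathrm{Spec}\,A$, the section $s$ divides a non-zero element of $A$. So on this open set there is a map $F^e_*\cM\rightarrow\cO$ sending $s$ to $1$. Set $b=1+p+\cdots+p^{f-1}$. For large $f$, the product of this map with $\sigma^b$ extends to a map $F^e_*\cM\rightarrow\omega^{1-p^f}$ on all of $M^s$, sending $s$ to $\sigma^b$. The trace $F^f_*\omega^{1-p^f}\rightarrow\cO$ sends $\sigma^b$ to $1$. The composite $F^{e+f}_*\cM\rightarrow\cO$ is a splitting along the divisor of $s$.
\end{proof}

We can now prove our main results.

\begin{theo}\label{main}
 Let $k$ be an algebraically closed field of characteristic $p>r^2(r-1)$. For every smooth connected projective curve over $k$ with $n\geq 1$ distinct marked points, the algebra $\mathbb{V}$ of conformal blocks of the modules $L_{\widehat{\mathfrak{sl}}_r}(\ell,\lambda)_\Z\otimes k$ is strongly $F$-regular. In particular, $\mathbb{V}^p$ is a direct summand of the $\mathbb{V}^p$-module $\mathbb{V}$.
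\end{theo}
\begin{proof}
 Take $\delta=\cO$, and choose $D$ to contain the marked points. By Proposition \ref{blocks}, $\mathbb{V}$ is a domain graded by the free abelian group of pairs $\gamma=(\ell,\vec\nu)$. If $\mu_r$ acts non-trivially on $\cL(\gamma)$, then $\mathbb{V}_\gamma=0$. Otherwise $\cL(\gamma)$ descends to $M^s$, and $\mathbb{V}_\gamma=H^0(M^s,\cL(\gamma))$, because the extra flags and the removal of a locus of codimension $2$ do not change sections.

Given a non-zero $a\in\mathbb{V}$, choose a non-zero component $s\in\mathbb{V}_{\gamma_0}$. By Proposition \ref{stable}, for all large $q=p^e$ there is a map $F^e_*\cL(\gamma_0)\rightarrow\cO$ on $M^s$ sending $s$ to $1$. Twisting it gives maps $\mathbb{V}_{\gamma_0+q\gamma}\rightarrow\mathbb{V}_\gamma$; since $p$ does not divide $r$, both sides are zero when $\cL(\gamma)$ does not descend. Extending by zero in the other degrees, we get a $p^{-e}$-linear map $\mathbb{V}\rightarrow\mathbb{V}$. For large $q$, no other component of $a$ has degree congruent to $\gamma_0$ modulo $q$, so this map sends $a$ to $1$. Applying the same construction to a splitting $F_*\cO\rightarrow\cO$ gives the last assertion.
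\end{proof}

\begin{theo}\label{moduli}
 Let $C$ be any smooth connected projective curve over an algebraically closed field of characteristic $p>r^2(r-1)$. For any determinant, marked points, flag types and weights, the moduli space of semistable parabolic bundles of rank $r$ on $C$ with these data is globally $F$-regular, if it is non-empty.
\end{theo}
\begin{proof}
 Let $M'$ be this moduli space, and choose $D$ to contain the marked points. The stack $\cP$ is a flag bundle over the stack of bundles with flags of the given types. The preimage in $\cP$ of the semistable locus for the given weights maps to $M'$, and the direct image of its structure sheaf is $\cO_{M'}$. This remains true after we remove a closed substack of codimension at least $2$. So there are an open subset $W\subset M^s$ and a dominant morphism $h:W\rightarrow M'$ with $h_*\cO_W=\cO_{M'}$.

If $\Delta$ is an effective Cartier divisor on $M'$, Proposition \ref{stable} gives a splitting of $M^s$ along the closure of $h^*\Delta$. Restricting to $W$ and applying $h_*$, we obtain a splitting of $\cO_{M'}\rightarrow F^e_*\cO_{M'}(\Delta)$.
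\end{proof}

\begin{corol}
 The conjecture of Mehta and Ramadas holds: for $p\geq 5$, the moduli spaces of semistable parabolic bundles of rank two with fixed determinant are Frobenius split on every smooth projective curve.
\end{corol}

The general properties of globally $F$-regular varieties \cite{Sm} also give:
\begin{corol}
 The moduli spaces in Theorem \ref{moduli} are Cohen-Macaulay, their local rings are strongly $F$-regular, and every nef line bundle on them has vanishing higher cohomology.
\end{corol}

\begin{rema}
 Theorem \ref{moduli} includes the case of no marked points, that is, the usual moduli spaces of semistable bundles with fixed determinant of any degree. The determinant must be fixed: if it is allowed to vary, the moduli space has a map to the Jacobian with direct image of the structure sheaf equal to $\cO_J$, so it can be Frobenius split only when $C$ is ordinary.
\end{rema}

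\end{document}
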